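\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\cf}{\mathcal F}
\newcommand{\ck}{\mathcal K}
\newcommand{\cs}{\mathcal S}
\newcommand{\ct}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\oplus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\begin{center}
{\Large\bf Curvature for Partial Isometry Cycles :\\[.15in]
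Approximate Subhomogeneity\\[.1in]
is not a Local Property}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.2in}

\begin{abstract}
A 2-cycle of partial isometries carries a curvature class in $K_0$. This class vanishes in finite dimensions, but in an AF algebra it can be the class of a nonzero projection. We use this to construct a separable locally subhomogeneous $C^*$-algebra which is not a direct limit of subhomogeneous $C^*$-algebras. The example also shows that the ASH algebras are not closed under direct limits. The same class shows that digraph algebras need not be perturbationally stable, and that the local characterisation of Glimm and Bratteli fails for limits of digraph algebras.
\end{abstract}

Many classes of operator algebras are defined as the direct limits of a family of building blocks. What can be checked in a given algebra is often less than this, namely that each finite subset lies close to some building block. For finite-dimensional $C^*$-algebras the theorems of Glimm \cite{gli} and Bratteli \cite{bra} say that, in the separable case, there is no difference. For homogeneous $C^*$-algebras Dadarlat and Eilers \cite{dad-eil} showed that there is one. For subhomogeneous $C^*$-algebras, which are the building blocks needed in the classification programme, the question has to our knowledge remained open. Is every separable locally subhomogeneous $C^*$-algebra approximately subhomogeneous (ASH)? (See \cite{thi} and \cite{enst} for the two notions.)

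We show that the answer is no. Our example is unital and of type I, and it is a direct limit of AH algebras. Each of its finite subsets lies close to the direct sum of a finite-dimensional algebra and one copy of $C(\TT^2)$. It still fails to be ASH after tensoring with any unital $C^*$-algebra, so there are also examples which absorb the Jiang--Su algebra $\mathcal Z$.

The same question arises for non-self-adjoint limit algebras, where the building blocks are the digraph algebras. Haworth \cite{haw} obtained a local characterisation for nest algebras with a fixed number of atoms, and another under a regularity hypothesis. We show that there is none in general. There is a subalgebra of the UHF algebra $M_{2^\infty}$ which is locally approximated by digraph subalgebras, and which is not isomorphic, even as a Banach algebra, to any direct limit of digraph algebras.

Both results start from the stable homology of Power \cite{pow}. In that theory projections are vertices, normalising partial isometries in the stable algebra are edges, and multiplicative relations between them are triangles. Embeddings are then studied through their action on $K_0 \op H_*$. The partial isometries of a cycle in \cite{pow} generate a finite-dimensional $C^*$-algebra. We keep the cycles and drop this requirement, and a new component of the invariant appears, a homomorphism
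\[
\kappa : H_2 \longrightarrow K_0 ,
\]
which we call curvature. For the discrete torus algebra of \cite[Example 3.8]{pow} we find a copy of the fundamental 2-cycle, inside an AF algebra, whose curvature is the class of a rank one projection. Every finite-dimensional representation of a subalgebra containing the cycle must annihilate the curvature. In a subhomogeneous algebra, on the other hand, such representations detect every nonzero projection. The counterexample comes from playing these two facts against each other.

Section 1 defines curvature and section 2 computes it in the basic example. Section 3 contains the main result, Theorem 3.2, together with a proof that 2-cycles are exactly what the construction requires. Section 4 shows that the discrete torus algebra has approximate inclusions which are far from all exact ones. Section 5 gives the non-self-adjoint counterexamples, one of which is triangular. The last two sections do not depend on section 3.

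Several of the ingredients have a history. Curvature is the obstruction class which Milnor \cite{mil} used for flat bundles. For almost commuting matrices, such as those of Voiculescu \cite{voi}, it corresponds to the winding number of Exel and Loring \cite{exe-lor}, and Dadarlat \cite{dad} has extended that number to general 2-homology classes of groups. Embeddings of $C(\TT^2)$ in AF algebras which do not kill the Bott class are due to Loring \cite{lor} and to Elliott and Loring \cite{ell-lor}. The one used here comes from the flux insertion operator of the quantum Hall effect \cite{con}, \cite{ass}. Algebras of convergent sequences were used by Dadarlat and Eilers \cite{dad-eil}. Their obstruction is a splitting in $K$-theory with coefficients which is particular to homogeneous blocks, whereas ours is the positivity of a class of rank zero. Perturbational stability for non-self-adjoint building blocks is studied in \cite{haw}, \cite{haw-pow} and \cite{pow-afa}.

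We shall use the following terms. A $C^*$-algebra is {\em subhomogeneous} if the dimensions of its irreducible representations have a finite bound, and it is {\em ASH} if it is a direct limit of such algebras. Quotients of subhomogeneous algebras are subhomogeneous, so an ASH algebra has an upward directed family of subhomogeneous $C^*$-subalgebras with dense union. A {\em digraph algebra} is an algebra of complex matrices containing all the diagonal matrices. A {\em digraph subalgebra} of an operator algebra is a subalgebra $E$ such that $C^*(E)$ is finite-dimensional and $E$ contains a masa of $C^*(E)$. A homomorphism is {\em star-extendible} if it extends to a $*$-homomorphism of the generated $C^*$-algebras. An algebra is {\em locally approximated} by a family of subalgebras if every finite subset lies within any prescribed distance of some member. For a closed subalgebra $\cc$ of a Banach algebra $\ca$ we write
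\[
c(\ca;\cc) = \{ (a_m)_{m\ge 1} : a_m \in \ca, \ \lim a_m \mbox{ exists and belongs to } \cc \},
\]
with the supremum norm. The coordinate maps are denoted $\pi_m$ and the limit map is denoted $\pi_\infty$. Standard facts on $K$-theory and AF algebras may be found in \cite{bla} and \cite{dav}.

\section{Formulation of Curvature}

Let $G$ be a partial order on a finite set $V$. Let $M_V$ be the matrix algebra with matrix units $e_{xy}$, $x,y \in V$, and let $A(G)$ be the digraph algebra spanned by the $e_{xy}$ with $x \le y$. The simplices of the complex $\Delta(G)$ are the chains $x_0 < \dots < x_n$. Thus an edge $(x,y)$ stands for the partial isometry $e_{xy}$, and a triangle $(x,y,z)$ stands for the relation $e_{xy}e_{yz} = e_{xz}$. The boundary of this triangle is $(x,y) + (y,z) - (x,z)$. By \cite[Theorem 2.1]{pow} the stable homology group $H_n(A(G))$ is the integral homology group $H_n(\Delta(G))$, and we use it in this form.

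Let $\cb$ be a unital Banach algebra and let $GL_0(\cb)$ be the identity component of its invertible group. A {\em lift} of $g \in GL_0(\cb)$ is an element $\tilde g$ above $g$ in the universal covering group, that is, a homotopy class of paths from $1$ to $g$. Lifts are multiplied pointwise, and the lifts of $1$ form the central subgroup $\pi_1(GL_0(\cb))$. Bott periodicity provides a natural homomorphism
\[
\pi_1(GL_0(\cb)) \to K_0(\cb), \qquad \gamma \mapsto [\gamma],
\]
which takes the loop $s \mapsto \exp(2\pi i s p)$ of an idempotent $p$ to $[p]$. For $\cb = M_n$ it is the winding number of the determinant.

\begin{definition}
A {\em flat system} over $G$ in $\cb$ is a family $w = \{w_{xy} : x \le y\}$ in $GL_0(\cb)$ such that $w_{xy}w_{yz} = w_{xz}$ whenever $x \le y \le z$. Choose lifts $\tilde w_{xy}$, and for each triangle $\sigma = (x,y,z)$ put
\[
\gamma_\sigma = \tilde w_{xy}\,\tilde w_{yz}\,\tilde w_{xz}^{-1} \ \in \ \pi_1(GL_0(\cb)).
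\]
The {\em curvature} of $w$ on a 2-cycle $\zeta = \sum n_\sigma \sigma$ is
\[
\kappa_w(\zeta) = \sum n_\sigma [\gamma_\sigma] \ \in \ K_0(\cb).
\]
\end{definition}

A flat system determines a homomorphism
\[
\rho_w : A(G) \to M_V \ot \cb, \qquad \rho_w(e_{xy}) = e_{xy} \ot w_{xy}.
\]
When the $w_{xy}$ are unitaries the images are partial isometries which normalise the diagonal algebra $\IC^V \ot 1$, and so $\rho_w$ transports the cycles of $A(G)$ to partial isometry cycles over $\cb$.

\begin{lemma}
Let $w$ be a flat system over $G$ in $\cb$.

(i) The curvature does not depend on the lifts, and it defines a homomorphism $\kappa_w : H_2(A(G)) \to K_0(\cb)$.

(ii) If $j : \cb \to \cb'$ is a continuous homomorphism into a unital Banach algebra, then the flat system $j(w_{xy}) + 1 - j(1)$ has curvature $j_* \circ \kappa_w$.

(iii) If $g_x \in GL_0(\cb)$ for $x \in V$, then the flat system $g_x w_{xy} g_y^{-1}$ has curvature $\kappa_w$.

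(iv) Every flat system sufficiently close to $w$ has curvature $\kappa_w$.

(v) If the $w_{xy}$ generate a finite-dimensional algebra, then $\kappa_w = 0$.
\end{lemma}

\begin{proof}
(i) A change of lifts is given by a 1-cochain with values in the central subgroup, and it changes $\gamma$ by the coboundary of that cochain. A coboundary vanishes on cycles. For $x<y<z<t$ the two bracketings of $\tilde w_{xy}\tilde w_{yz}\tilde w_{zt}$ give $\gamma_{xyz}\gamma_{xzt} = \gamma_{yzt}\gamma_{xyt}$, so $\kappa_w$ vanishes on boundaries.

(ii) This is the naturality of the Bott map.

(iii) The lifts $\tilde g_x \tilde w_{xy}\tilde g_y^{-1}$ give the same central elements $\gamma_\sigma$.

(iv) Let $w'$ be flat and put $w_{xy}(s) = (1-s)w_{xy} + s w'_{xy}$. If $w'$ is close enough to $w$ then these elements are invertible, and each loop
\[
s \mapsto w_{xy}(s)\,w_{yz}(s)\,w_{xz}(s)^{-1}
\]
stays in the convex set $\{g : \|g-1\| < 1\}$. The loop is therefore contractible and lifts to a closed path. Lifting the paths $w_{xy}(s)$ from $\tilde w_{xy}$ thus produces lifts of $w'$ with the same $\gamma_\sigma$.

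(v) Let $R$ be the finite-dimensional algebra generated by $1$ and the $w_{xy}$. Its invertible group is connected and contains the $w_{xy}$, so by (ii) we may compute in $R$. The quotient of $R$ by its radical is a direct sum of matrix algebras, and the quotient map is an isomorphism on $K_0$. Using (ii) again we may assume that $R = M_n$. Let $a(x,y)$ be the logarithm of $\det w_{xy}$ obtained by continuation along $\tilde w_{xy}$. Then $2\pi i[\gamma_\sigma] = a(\partial \sigma)$, and so $2\pi i\,\kappa_w(\zeta) = a(\partial\zeta) = 0$.
\end{proof}

Part (v) explains why curvature is not seen in \cite{pow}, where every cycle lies in a finite-dimensional algebra.

\section{Identification of a Positive Curvature Class}

The invertible group of a unital AF algebra is connected, so all of its invertible elements have lifts. The next lemma gives two commuting unitaries whose lifts do not commute.

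\begin{lemma}
There is a unital type I AF algebra $Q$ which contains a nonzero projection $p$ and commuting unitaries $u_1, u_2$, with $C^*(u_1,u_2) \cong C(\TT^2)$, such that
\[
\tilde u_1 \tilde u_2 = \gamma \,\tilde u_2 \tilde u_1,
\]
where $\gamma$ is the class of the loop $s \mapsto \exp(2\pi i s p)$.
\end{lemma}

\begin{proof}
Let $\delta_1, \delta_2$ be the standard generators of $\ZZ^2$ and define the shifts $(S_j\xi)(n) = \xi(n + \delta_j)$ on $\ell^2(\ZZ^2)$. The Fourier transform identifies this space with $L^2(\TT^2)$, and identifies $C^*(S_1,S_2)$ with the multiplication algebra $C(\TT^2)$.

Let $D_k$ be the algebra of multiplications by functions constant on the dyadic squares of side $2^{-k}$, and let $V_k \subseteq L^2(\TT^2)$ be the space of these functions. Since $V_k$ reduces $D_k$, the sums $D_k + B(V_k)$ form an increasing sequence of finite-dimensional $C^*$-algebras. Their closed union is
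\[
Q = D + \ck,
\]
where $\ck$ is the algebra of compact operators and $D$ is the closed union of the $D_k$. Thus $Q$ is AF, and it is of type I because $Q/\ck$ is commutative. The commutative AF algebra $D$ contains $S_1$ and $S_2$.

Regard $\ZZ^2$ as a subset of $\IC$ and let $z_0 = (1+i)/2$. Let $\Omega$ be the operator of multiplication by $(n - z_0)/|n - z_0|$ on $\ell^2(\ZZ^2)$. Let $a_j(n) \in (-\pi,\pi)$ be the signed angle which the segment from $n$ to $n + \delta_j$ subtends at $z_0$. The function $a_j$ vanishes at infinity, so it defines a compact multiplication operator. Hence
\[
u_j(s) = e^{isa_j}S_j, \qquad 0 \le s \le 1,
\]
is a path of unitaries in $Q$. It runs from $S_j$ to $u_j = \Omega^* S_j \Omega$. In particular $u_1$ and $u_2$ commute and generate a copy of $C(\TT^2)$.

The sum
\[
a_1(n) + a_2(n+\delta_1) - a_1(n+\delta_2) - a_2(n)
\]
is the total angle subtended at $z_0$ by the boundary of the unit square with lower left corner $n$. It equals $2\pi$ for $n = 0$ and is zero otherwise. So if $p$ is the rank one projection onto the basis vector at $0$, then
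\[
u_1(s)u_2(s) = \exp(2\pi i s p)\,u_2(s)u_1(s).
\]
Define $\tilde u_j$ by following a path of unitaries in $D$ from $1$ to $S_j$, and then the path $u_j(s)$. The pointwise commutator of the two paths is $1$ on the first part, because $D$ is commutative, and is $\exp(2\pi i s p)$ on the second.
\end{proof}

For integral 1-cocycles $\alpha, \beta$ on $\Delta(G)$ the cup product is given by $(\alpha \cup \beta)(x,y,z) = \alpha(x,y)\beta(y,z)$. We put $\alpha(x,x) = \beta(x,x) = 0$.

\begin{definition}
The partial order $G$ is {\em toral} if it is connected and there are integral 1-cocycles $\alpha, \beta$ and a 2-cycle $\zeta$ for which the integer $\nu = \langle \alpha \cup \beta, \zeta \rangle$ is nonzero. We choose the sign of $\zeta$ so that $\nu > 0$.
\end{definition}

\begin{example}
Let $D_4$ now denote the 4-cycle, the order in which each of two minimal elements lies below each of two maximal elements. Its complex is a circle. The discrete torus algebra $A(D_4) \ot A(D_4) \subseteq M_{16}$ belongs to the product order, whose complex triangulates $\TT^2$. This order is toral, with $\zeta$ the fundamental cycle and $\nu = 1$. The face order of any triangulated closed orientable surface of positive genus is toral as well.
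\end{example}

\begin{theorem}
Let $G$ be toral, let $Q, p, u_1, u_2$ be as in Lemma 2.1, and let $C = C^*(u_1,u_2)$.

(i) The unitaries $w_{xy} = u_2^{\beta(x,y)}u_1^{\alpha(x,y)}$ form a flat system in $Q$, and $\kappa_w(\zeta) = \nu[p]$.

(ii) There is a class $b \in K_0(C)$ which is annihilated by every character of $C$ and whose image in $K_0(Q)$ is $\nu[p]$.
\end{theorem}

\begin{proof}
(i) The system is flat because $\alpha, \beta$ are cocycles and $u_1, u_2$ commute. Take $\tilde w_{xy} = \tilde u_2^{\beta(x,y)}\tilde u_1^{\alpha(x,y)}$. Since $\gamma$ is central, Lemma 2.1 gives
\[
\tilde w_{xy}\tilde w_{yz} = \gamma^{\alpha(x,y)\beta(y,z)}\,\tilde w_{xz},
\]
and summing over $\zeta$ gives the formula.

(ii) The $u_j$ do not lie in $GL_0(C)$, so we pass to the stable algebra, as in the definition of Milnor's symbols \cite{mil-k}. The commuting unitaries
\[
U_1 = \diag(u_1,u_1^*,1), \qquad U_2 = \diag(u_2,1,u_2^*)
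\]
lie in $GL_0(M_3(C))$. Thus
\[
W_{xy} = U_2^{\beta(x,y)}U_1^{\alpha(x,y)} = \diag\bigl(w_{xy},\,u_1^{-\alpha(x,y)},\,u_2^{-\beta(x,y)}\bigr)
\]
is a flat system in $M_3(C)$. Let $b = \kappa_W(\zeta) \in K_0(M_3(C)) = K_0(C)$. A character of $C$ carries $W$ to a flat system in $M_3$, and so it annihilates $b$, by Lemma 1.2 (ii) and (v).

The image of $b$ in $K_0(Q)$ can be computed with any lifts in $M_3(Q)$. Use the diagonal lifts with entries $\tilde w_{xy}$, $\tilde u_1^{-\alpha(x,y)}$ and $\tilde u_2^{-\beta(x,y)}$. The last two entries satisfy the flatness relations in the covering group, so the result is $\kappa_w(\zeta) = \nu[p]$.
\end{proof}

\section{Locally subhomogeneous $C^*$-algebras}

The next theorem isolates the obstruction. Tensor products are spatial.

\begin{theorem}
Let $C$ be a commutative unital $C^*$-subalgebra of a unital $C^*$-algebra $Q$. Suppose that some $b \in K_0(C)$ is annihilated by every character of $C$, and that its image in $K_0(Q)$ is the class of a nonzero projection $q \in M_l(Q)$. Then $c(Q;C) \ot B$ is not ASH for any nonzero unital $C^*$-algebra $B$.
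\end{theorem}

\begin{proof}
Let $Y$ be the spectrum of $C$ and put
\[
\ca = c(Q;C) \ot B = c(Q \ot B; C \ot B).
\]
Each $\pi_m$ maps $\ca$ onto $Q \ot B$, and $\pi_\infty$ maps $\ca$ onto $C(Y,B)$. For $t \in Y$ let $\theta_t : \ca \to B$ be the surjection $\theta_t(a) = \pi_\infty(a)(t)$. We use the same symbols for the induced maps on matrices.

Suppose that $\{A_k\}$ is an upward directed family of subhomogeneous $C^*$-subalgebras with dense union. The constant sequences give an embedding $C \to \ca$. By the continuity of $K_0$ we may assume, after passing to a cofinal family, that every $A_k$ contains the unit and the entries of two fixed projections $e, f \in M_n(\ca)$, where $[e]-[f]$ is the image of $b$.

Call a finite-dimensional representation $\rho$ of $A_k$ {\em balanced} if $\rho(e)$ and $\rho(f)$ have equal rank. A direct sum of balanced representations is balanced. We say that $\rho$ factors through a $*$-homomorphism $\pi$ if $\|\rho(a)\| \le \|\pi(a)\|$ for all $a \in A_k$.

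\medskip
{\em Step 1. There is an index $k$ such that every finite-dimensional representation of $A_k$ which factors through $\pi_\infty$ is balanced.}

Fix $t \in Y$. On $C$ the map $\theta_t$ is a character followed by the inclusion of the scalars, so $[\theta_t(e)] = [\theta_t(f)]$. Hence, for some $r$, the images under $\theta_t$ of $e' = e \op 1_r$ and $f' = f \op 1_r$ are the initial and final projections of a partial isometry. Approximating a preimage of this partial isometry we obtain an index $k(t)$ and an element $a \in M_{n+r}(A_{k(t)})$ such that
\[
\|\theta_s(a^*a - e')\| < \tfrac12, \qquad \|\theta_s(aa^* - f')\| < \tfrac12
\]
for $s = t$, and hence for all $s$ in a neighbourhood of $t$. Finitely many of these neighbourhoods cover $Y$. Choose $k$ beyond the corresponding indices $k(t)$.

Let $\rho$ be an irreducible representation of $A_k$ which factors through $\pi_\infty$. As a representation of $\pi_\infty(A_k)$ it is contained in the restriction of an irreducible representation of $C(Y,B)$, and the latter factors through evaluation at some point $s$. So $\rho$ factors through $\theta_s$. Take the element $a$ belonging to a neighbourhood which contains $s$. The rank of $\rho(e')$ is then the number of eigenvalues of $\rho(a)^*\rho(a)$ exceeding $\frac12$, and the rank of $\rho(f')$ is the corresponding number for $\rho(a)\rho(a)^*$. These numbers agree, so $\rho$ is balanced.

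\medskip
{\em Step 2. For this $k$ and all large $m$, every finite-dimensional representation of $A_k$ which factors through $\pi_m$ is balanced.}

If not, then for infinitely many $m$ there is an unbalanced irreducible representation $\rho_m$ of $A_k$ which factors through $\pi_m$. Since $A_k$ is subhomogeneous we may assume that all the $\rho_m$ act on one finite-dimensional space. Let $\rho$ be their pointwise limit along a free ultrafilter. Then $\rho$ is a representation, and it factors through $\pi_\infty$ because $\|\pi_m(a)\| \to \|\pi_\infty(a)\|$. The trace of $\rho(e) - \rho(f)$ is a limit of nonzero integers, so $\rho$ is unbalanced. This contradicts Step 1.

\medskip
{\em Step 3. For every $m$ there is an unbalanced finite-dimensional representation of $A_k$ which factors through $\pi_m$.}

The algebras $\pi_m(A_j)$ have dense union in $Q \ot B$, and
\[
[\pi_m(e)] - [\pi_m(f)] = [q \ot 1] \quad \mbox{in } K_0(Q \ot B).
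\]
For some $j \ge k$ there is a projection $q' \in M_l(\pi_m(A_j))$ equivalent to $q \ot 1$, and in particular $q' \ne 0$. By the continuity of $K_0$ we may enlarge $j$ so that
\[
[\pi_m(e)] - [\pi_m(f)] = [q'] \quad \mbox{in } K_0(\pi_m(A_j)).
\]
Choose an irreducible representation $\sigma$ of $\pi_m(A_j)$ with $\sigma(q') \ne 0$. It is finite-dimensional, and the ranks of $\sigma\pi_m(e)$ and $\sigma\pi_m(f)$ differ by the rank of $\sigma(q')$. So the restriction of $\sigma\pi_m$ to $A_k$ is unbalanced.

\medskip
Steps 2 and 3 are incompatible, and the theorem follows.
\end{proof}

\begin{theorem}
There is a separable unital type I $C^*$-algebra $\cf$ with the following properties.

(i) $\cf$ is the closed union of an increasing sequence of AH algebras, each of which is the direct sum of an AF algebra and $C(\TT^2)$.

(ii) $\cf$ is locally approximated by $C^*$-subalgebras isomorphic to $F \op C(\TT^2)$, with $F$ finite-dimensional.

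(iii) $\cf$ is not ASH, and neither is $\cf \ot B$ for any nonzero unital $C^*$-algebra $B$.
\end{theorem}

\begin{proof}
Let $Q$ and $C \cong C(\TT^2)$ be as in Theorem 2.4, with $G$ the discrete torus, and let $\cf = c(Q;C)$. This is an extension of $C$ by the $c_0$-sum of copies of $Q$, so it is separable and of type I. The sequences which are constant from the $(m+1)$th term onwards form a subalgebra isomorphic to $Q^m \op C$. These subalgebras increase and have dense union. This gives (i), and (ii) follows. Part (iii) follows from Theorem 2.4 (ii), with $\nu = 1$, and Theorem 3.1.
\end{proof}

\begin{corollary}
A separable locally subhomogeneous $C^*$-algebra need not be ASH, and a direct limit of a sequence of separable ASH algebras need not be ASH. Both statements remain true within the class of unital algebras which absorb $\mathcal Z$, or any given UHF algebra of infinite type.
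\end{corollary}

\begin{proof}
Use $\cf \ot B$, where $B$ is $\IC$, or $\mathcal Z$, or the UHF algebra. In each case $B$ is ASH, and so each $(Q^m \op C) \ot B$ is ASH.
\end{proof}

One may try to replace the torus by another complex. The next theorem shows that this can be done precisely when the complex carries a 2-cycle. We need the following result of Enders and Shulman \cite{end-shu}: if $X$ is a compact metrisable space with $\dim X \le 2$ and $H^2(X;\IQ) = 0$, then every $*$-homomorphism $C(X) \to \prod M_{n_k}/\bigoplus M_{n_k}$ lifts to a $*$-homomorphism into $\prod M_{n_k}$.

\begin{theorem}
For a finite simplicial complex $X$ the following are equivalent.

(i) $X$ has no nonzero simplicial 2-cycle.

(ii) The algebra $c(Q;\phi(C(X)))$ is ASH for every unital AF algebra $Q$ and every unital $*$-homomorphism $\phi : C(X) \to Q$.
\end{theorem}

\begin{proof}
Assume (i). The boundary of a 3-simplex is a nonzero 2-cycle, so $\dim X \le 2$. Also $H^2(X;\IQ) = 0$. By the result just quoted, a unital completely positive map from $C(X)$ to a matrix algebra is close to a $*$-homomorphism on a given finite set, provided that it is nearly multiplicative on a suitable finite set. The estimates do not depend on the matrix size, and so they hold for all finite-dimensional $C^*$-algebras.

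Let $Q$ be the closed union of finite-dimensional $C^*$-algebras $Q_1 \subseteq Q_2 \subseteq \cdots$. Composing $\phi$ with conditional expectations onto the $Q_m$, and perturbing, we obtain $*$-homomorphisms $\phi_m : C(X) \to Q_m$ which converge pointwise to $\phi$. Let $A_k$ consist of the sequences
\[
(a_1, \dots, a_k, \phi_{k+1}(f), \phi_{k+2}(f), \dots), \qquad a_i \in Q_k, \ f \in C(X).
\]
These are subhomogeneous $C^*$-algebras, they increase with $k$, and their union is dense in $c(Q;\phi(C(X)))$. This proves (ii).

Now suppose that (i) fails, and let $Y$ be a component of the 2-skeleton which carries a nonzero 2-cycle. Then $H^2(Y;\IQ) \ne 0$, so there is a line bundle $L$ on $Y$ whose Chern class has infinite order. The class $b = [L] - [1]$ is annihilated by characters, and $b$ and $[1]$ are linearly independent in the finitely generated group $K_0(C(Y))$. Choose a homomorphism $\chi : K_0(C(Y)) \to \ZZ$ with $\chi([1]) = 0$ and $\chi(b) > 0$.

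By the universal coefficient theorem \cite{bla}, $\chi$ is the index map of an even Fredholm module, whose two representations we may take to be unital. Its operator has index $\chi([1]) = 0$ and so may be taken to be unitary. Identify the two Hilbert spaces by means of this unitary, and add the same faithful representation to both. We obtain faithful unital representations $\phi_+, \phi_-$ of $C(Y)$ on a separable Hilbert space, which agree modulo $\ck$, such that $\chi([e])$ is the relative index of $\phi_+(e)$ and $\phi_-(e)$ for each projection $e$.

The range of $\phi_-$ lies in a commutative $C^*$-algebra $D$ generated by countably many spectral projections. The algebra $Q = D + \ck$ is AF, being an extension of AF algebras \cite{dav}, and it contains the range of $\phi_+$. With $p$ a rank one projection we have
\[
(\phi_+)_*b = (\phi_-)_*b + \chi(b)[p] \quad \mbox{in } K_0(Q).
\]
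The first term on the right is zero, because characters separate the elements of $K_0(D)$. By Theorem 3.1, (ii) fails for the map $f \mapsto \phi_+(f|_Y)$.
\end{proof}

\begin{remark}
Building blocks of dimension two cannot be replaced in Theorem 3.2 by one-dimensional noncommutative CW complexes. Those are semiprojective \cite{elp}, and a separable algebra which they locally approximate is a direct limit of them (see \cite{thi}). Nor can the $\mathcal Z$-stable examples be made simple, since simple separable unital $\mathcal Z$-stable locally ASH algebras are ASH by classification \cite{egln}. Our argument depends on quotients, and it does not decide the case of simple algebras which are not $\mathcal Z$-stable.
\end{remark}

\section{Inclusions of digraph algebras}

We turn to non-self-adjoint algebras. An algebra is {\em locally finite} if each of its finite subsets generates a finite-dimensional subalgebra.

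\begin{definition}
A homomorphism $\phi$ from $A(G)$ to a Banach algebra $\ca$ is {\em inaccessible} if there is an $\epsilon > 0$ such that no homomorphism $\psi : A(G) \to \ca$ with $\|\psi - \phi\| < \epsilon$ has its range in a dense locally finite subalgebra of $\ca$.
\end{definition}

A continuous surjective homomorphism $\Theta$ carries dense locally finite subalgebras to dense locally finite subalgebras. So if $\Theta \circ \phi$ is inaccessible then so is $\phi$.

\begin{lemma}
If $w$ is a flat system in a unital AF algebra $Q$ and $\kappa_w \ne 0$, then $\rho_w : A(G) \to M_V \ot Q$ is inaccessible.
\end{lemma}

\begin{proof}
Let $\rho$ be a homomorphism close to $\rho_w$, with range in a dense locally finite subalgebra $R$. The element $g = \sum_x (e_{xx} \ot 1)\rho(e_{xx})$ tends to $1$ as $\rho$ tends to $\rho_w$, and $g\rho(e_{xx}) = (e_{xx} \ot 1)g$. Conjugating $\rho$ and $R$ by $g$ we may assume that $\rho(e_{xx}) = e_{xx} \ot 1$ for all $x$. Then $\rho = \rho_{w'}$ for a flat system $w'$ close to $w$, and $\kappa_{w'} = \kappa_w$ by Lemma 1.2 (iv).

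Since $R$ contains each $e_{xx} \ot 1$, the spaces
\[
R_{xy} = \{a \in Q : e_{xy} \ot a \in R\}, \qquad x,y \in V,
\]
are dense in $Q$. They satisfy $R_{xy}R_{yz} \subseteq R_{xz}$. Fix $o \in V$, and for each $x$ choose $g_x \in R_{ox}$ and $h_x \in R_{xo}$ close to $1$. The invertible element $g_xh_x$ lies in the unital locally finite algebra $R_{oo}$, which therefore contains its inverse. Hence $g_x^{-1} = h_x(g_xh_x)^{-1}$ belongs to $R_{xo}$.

It follows that the flat system $g_xw'_{xy}g_y^{-1}$ lies in $R_{oo}$, and so generates a finite-dimensional algebra. By Lemma 1.2 (iii) and (v) we get $\kappa_{w'} = 0$, a contradiction.
\end{proof}

The homomorphism $\rho_w$ is not star-extendible. However it can be realised, up to scalar factors, as the compression of a star-extendible embedding to a semi-invariant projection in the sense of Sarason \cite{sar}. The construction below does this without leaving the matrix algebras over $Q$. Let $d_x$ be the number of vertices $y$ with $y \ge x$, and put
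\[
w^\circ_{xy} = (d_y/d_x)^{1/2}w_{xy}.
\]
By Lemma 1.2 (iii) this flat system has the same curvature as $w$.

\begin{lemma}
Let $w$ be a flat system of unitaries in a unital $C^*$-algebra $Q$. Let $\cb = M_V \ot M_V(Q)$ and let $\phi(a) = a \ot 1$ for $a \in M_V$. There are projections $P_0, P_1, P_2$ in $\cb$, with sum $1$ and commuting with each $\phi(e_{xx})$, such that

(i) $P_i\phi(a)P_j = 0$ whenever $i > j$ and $a \in A(G)$,

(ii) there is a $*$-isomorphism of $P_1\cb P_1$ onto $M_V \ot Q$ which takes $P_1\phi(a)P_1$ to $\rho_{w^\circ}(a)$ for every $a \in A(G)$.
\end{lemma}

\begin{proof}
Let $q_x \in M_V(Q)$ be the diagonal projection onto the coordinates $y \ge x$. Let $r_x$ be the row, indexed by $V$, with entry $w_{xy}$ at each $y \ge x$ and with zeros elsewhere. Then $r_xr_x^* = d_x1$, and flatness gives
\[
q_y \le q_x, \qquad r_xq_y = w_{xy}r_y \qquad (x \le y).
\]
Put $s_x = d_x^{-1/2}r_x$ and $n_x = q_x - s_x^*s_x$. Thus $n_x$ is the largest projection below $q_x$ which $r_x$ annihilates. For $x \le y$ we have $r_xn_y = w_{xy}r_yn_y = 0$, and so $n_y \le n_x$. Define
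\[
P_0 = \sum_x e_{xx} \ot n_x, \qquad P_1 = \sum_x e_{xx} \ot s_x^*s_x, \qquad P_2 = 1 - P_0 - P_1.
\]
The inequalities $n_y \le n_x$ and $q_y \le q_x$ say that $P_0$ and $P_0 + P_1$ are invariant under $\phi(A(G))$. This is (i).

The operator $s = \sum_x e_{xx} \ot s_x$ satisfies $ss^* = 1$ and $s^*s = P_1$, so $a \mapsto sas^*$ is a $*$-isomorphism of $P_1\cb P_1$ onto $M_V \ot Q$. For $x \le y$ it takes $P_1\phi(e_{xy})P_1$ to $e_{xy} \ot s_xs_y^*$, and
\[
s_xs_y^* = (d_xd_y)^{-1/2}\,r_xq_yr_y^* = (d_xd_y)^{-1/2}\,d_y\,w_{xy} = w^\circ_{xy}. \qedhere
\]
\end{proof}

\begin{theorem}
If $G$ is toral then there is a unital AF algebra $Q'$ and an inaccessible unital star-extendible embedding $\Phi : A(G) \to A(G) \ot Q'$.
\end{theorem}

\begin{proof}
Apply Lemma 4.3 to the system $w$ of Theorem 2.4 (i), and identify $P_1\cb P_1$ with $M_V \ot Q$. Since $G$ is toral it contains a chain $x_0 < x_1 < x_2$. The formula
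\[
\iota(a) = \sum_{i,j=0}^2 e_{x_ix_j} \ot P_iaP_j
\]
defines a $*$-homomorphism $\iota : \cb \to M_V \ot \cb$. By Lemma 4.3 (i) it maps $\phi(A(G))$ into $A(G) \ot \cb$. Also $\iota(1)$ lies in $\IC^V \ot \cb$. Let $Q' = \cb \ot M_V$ and define
\[
\Phi(a) = \iota(\phi(a)) \ot 1 + (1 - \iota(1)) \ot a, \qquad a \in M_V.
\]
This is a unital $*$-homomorphism from $M_V$ to $M_V \ot Q'$, and it maps $A(G)$ into $A(G) \ot Q'$.

Taking the $(x_1,x_1)$ entry is a homomorphism $\Theta$ of $A(G) \ot Q'$ onto $Q'$, and
\[
\Theta\Phi(a) = \rho_{w^\circ}(a) \ot 1 + (1 - P_1) \ot a, \qquad a \in A(G).
\]
The elements $E_{xy} = (e_{xy} \ot 1) \ot 1 + (1-P_1) \ot e_{xy}$ form a unital system of matrix units in $Q'$. They give a factorisation $Q' = M_V \ot Q''$, in which their commutant $Q''$ is AF. The map $j(a) = (1 \ot a) \ot 1$ is an injective $*$-homomorphism of $Q$ into $Q''$, and
\[
\Theta\Phi(e_{xy}) = E_{xy}\,w''_{xy}, \qquad \mbox{where} \quad w''_{xy} = j(w^\circ_{xy}) + 1 - j(1).
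\]
Thus $\Theta\Phi = \rho_{w''}$. By Lemma 1.2 (ii) we have $\kappa_{w''}(\zeta) = \nu[j(p)]$. This is nonzero, since $j(p)$ is a nonzero projection in an AF algebra. By Lemma 4.2 the map $\Theta\Phi$ is inaccessible, and hence so is $\Phi$.
\end{proof}

As in \cite{haw} and \cite{haw-pow}, a family of digraph algebras is {\em perturbationally stable} if, for each member $A_1$ and each $\epsilon > 0$, there is a $\delta > 0$ with the following property. Whenever $A_2$ is a member, and a star-extendible embedding $A_1 \to C^*(A_2)$ carries the unit ball to within $\delta$ of $A_2$, that embedding lies within $\epsilon$ of a star-extendible embedding $A_1 \to A_2$.

\begin{corollary}
Let $G$ be toral. Then the family of algebras $A(G) \ot B$, with $B$ a finite-dimensional $C^*$-algebra, is not perturbationally stable. This remains so if arbitrary algebra homomorphisms are allowed as the perturbed maps.
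\end{corollary}

\begin{proof}
Let $Q'$ be the closed union of unital finite-dimensional $C^*$-subalgebras $B_1 \subseteq B_2 \subseteq \cdots$. Perturbing matrix units we obtain, for large $k$, unital $*$-homomorphisms $\Phi_k : M_V \to M_V \ot B_k$ with $\|\Phi_k - \Phi\| \to 0$. Then $\dist(\Phi_k(a), A(G) \ot B_k) \to 0$, uniformly on the unit ball of $A(G)$. On the other hand the union of the algebras $A(G) \ot B_k$ is dense and locally finite. So the homomorphisms from $A(G)$ into these algebras stay at a fixed positive distance from $\Phi$.
\end{proof}

\section{Limit algebras}

Say that a Banach algebra $\ca$ is a {\em digraph limit in the wide sense} if there are digraph algebras $E_k$ and homomorphisms $\lambda_k : E_k \to \ca$ whose ranges increase and have dense union. This covers every Banach algebra direct limit of a sequence of digraph algebras, whether or not the connecting maps are regular, star-extendible or injective. The property passes to images under continuous surjective homomorphisms.

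\begin{lemma}
Let $E$ be a digraph algebra and let $\pi : E \to A(G)$ be a surjective homomorphism. Then there is a homomorphism $\sigma : A(G) \to E$ such that $\pi\sigma$ is the identity.
\end{lemma}

\begin{proof}
Let $f_{ij}$ denote the matrix units which span $E$. The nonzero idempotents $\pi(f_{ii})$ are orthogonal with sum $1$, and they are primitive because their corners are one-dimensional. Any two such families in a finite-dimensional algebra are conjugate, up to order. After composing $\pi$ with an inner automorphism and relabelling, we may therefore assume that $\pi(f_{xx}) = e_{xx}$ for $x \in V$.

For $x \le y$, surjectivity now shows that $f_{xy} \in E$ and that $\pi(f_{xy}) = c_{xy}e_{xy}$ with $c_{xy} \ne 0$. These scalars satisfy $c_{xy}c_{yz} = c_{xz}$, and we may take $\sigma(e_{xy}) = c_{xy}^{-1}f_{xy}$.
\end{proof}

\begin{theorem}
Let $G$ be toral. There is a separable unital operator algebra $\cf_G$ which is locally approximated by unital digraph subalgebras star-extendibly isomorphic to algebras $A(G) \ot B$, with $B$ a finite-dimensional $C^*$-algebra, and which is not a digraph limit in the wide sense.
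\end{theorem}

\begin{proof}
With $\Phi$ as in Theorem 4.4 let
\[
\cf_G = c\bigl(A(G) \ot Q';\, \Phi(A(G))\bigr).
\]
The sequences which are constant from the $(m+1)$th term onwards form a subalgebra star-extendibly isomorphic to $A(G) \ot ((Q')^m \op \IC)$. These subalgebras have dense union, and this gives the local approximation.

Suppose that $\lambda_k : E_k \to \cf_G$ are homomorphisms whose ranges increase to a dense subalgebra $R$. Since $A(G)$ is finite-dimensional, the map $\Phi^{-1}\pi_\infty\lambda_k : E_k \to A(G)$ is surjective for some $k$. Let $\sigma$ be a right inverse as in Lemma 5.1. The homomorphisms $\psi_m = \pi_m\lambda_k\sigma$ converge to $\Phi$ pointwise, and hence in norm. But the range of $\psi_m$ lies in $\pi_m(R)$, which is a dense locally finite subalgebra of $A(G) \ot Q'$. This contradicts the inaccessibility of $\Phi$.
\end{proof}

The algebra $\cf_G$ has a large centre. This can be removed by the device which Glimm \cite{gli2} used to produce subquotients, and so the failure occurs even in the setting of full matrix algebras.

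\begin{theorem}
The UHF algebra $M_{2^\infty}$ is generated by a closed unital subalgebra $\ca$ with the following properties.

(i) $\ca$ is locally approximated by digraph subalgebras $E$ for which $C^*(E)$ is a unital full matrix subalgebra of $M_{2^\infty}$.

(ii) $\ca$ is not a digraph limit in the wide sense.
\end{theorem}

\begin{proof}
Let $\cf_G$ be as in Theorem 5.2 and let $\cc = C^*(\cf_G)$. We first choose unital digraph subalgebras $E_k$ of $\cc$ and unitaries $v_k \in \cc$ such that the algebras $C_k = C^*(E_k)$ increase and
\[
v_kE_kv_k^* \subseteq \cf_G, \qquad \|v_k - 1\| < 1/k, \qquad \dist(a,E_k) \to 0 \ \ (a \in \cf_G).
\]
Begin with $C_0 = \IC 1$. Given $C_{k-1}$, approximate its matrix units by $*$-polynomials in finitely many elements of $\cf_G$. Choose a unital digraph subalgebra $E \subseteq \cf_G$ which nearly contains these elements, and which contains to within $1/k$ the first $k$ terms of a fixed dense sequence in $\cf_G$. If the approximations are close enough, the perturbation lemma of Glimm and Bratteli \cite[Lemma III.3.2]{dav} gives a unitary $v_k$ with $\|v_k - 1\| < 1/k$ and $v_kC_{k-1}v_k^* \subseteq C^*(E)$. Put $E_k = v_k^*Ev_k$. Note that the closed union of the $C_k$ contains $\cf_G$ and so equals $\cc$.

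Represent $C_k$ faithfully, with multiplicity one, on a Hilbert space $H_k$. Then $E_k$ contains a masa of $B(H_k)$. Choose a power of two $N_k \ge 2$ so large that $H_{k+1}$, as a $C_k$-module, can be identified with a submodule of $H_k \ot \IC^{N_k}$. Let $L_1$ be a Hilbert space properly containing $H_1$ whose dimension is a power of two, and let $L_{k+1} = L_k \ot \IC^{N_k}$. Each $H_k$ is a proper subspace of $L_k$, and the limit of the algebras $B(L_k)$ under the maps $a \mapsto a \ot 1$ is $M_{2^\infty}$.

The subalgebras
\[
\cs_k = \{a \in B(L_k) : aH_k \subseteq H_k, \ a|_{H_k} \in C_k\}
\]
increase with $k$, compatibly with the restriction maps $\cs_k \to C_k$. So restriction extends to a contractive homomorphism $\pi : \cs \to \cc$ on their closed union $\cs$. On the closed union of the $C^*$-algebras $\cs_k \cap \cs_k^*$ the map $\pi$ is a $*$-homomorphism with dense range. Hence $\pi$ is surjective, and by lifting logarithms we obtain unitaries $\hat v_k \in \cs \cap \cs^*$ with $\pi(\hat v_k) = v_k$ and $\hat v_k \to 1$.

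Let $\ca = \pi^{-1}(\cf_G)$. Since $\pi$ maps $\ca$ onto $\cf_G$, (ii) follows from Theorem 5.2.

For (i) let $\hat E_k = \{a \in \cs_k : \pi(a) \in E_k\}$. This algebra contains a masa of $B(L_k)$. It also contains every operator which vanishes on $H_k$, and so it generates $B(L_k)$. Moreover $\hat v_k\hat E_k\hat v_k^* \subseteq \ca$. Given $a \in \ca$ choose $a_k \in \cs_k$ with $a_k \to a$, and $e_k \in E_k$ with $e_k \to \pi(a)$. Replace the restriction of $a_k$ to $H_k$ by $e_k$, leaving $a_k$ unchanged on the orthogonal complement. The result lies in $\hat E_k$, and its distance from $a_k$ is $\|e_k - \pi(a_k)\|$, which tends to zero. Thus $\dist(a, \hat v_k\hat E_k\hat v_k^*) \to 0$, and (i) holds. Finally $C^*(\ca)$ contains every $\hat v_kB(L_k)\hat v_k^*$, and so it is all of $M_{2^\infty}$.
\end{proof}

Recall that $\ca$ is {\em triangular} if $\ca \cap \ca^*$ is a masa in $C^*(\ca)$. Our last result shows that the regularity hypothesis in Haworth's characterisation \cite[Theorem 3.11]{haw} is needed even for such algebras.

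\begin{theorem}
There is a separable unital triangular operator algebra which is locally approximated by digraph subalgebras, but which is not the closed union of an increasing sequence of digraph subalgebras.
\end{theorem}

\begin{proof}
Let $G$ be toral, and take $\cb, \phi, P_0, P_1, P_2$ from Lemma 4.3, applied to the system $w$ of Theorem 2.4 (i). The projections $g_{ix} = P_i\phi(e_{xx})$ are orthogonal with sum $1$. Write the AF algebra $\cb$ as the closed union of increasing finite-dimensional $C^*$-algebras $B_k$ which contain these projections. Choose compatible matrix unit systems for the $B_k$ in which the $g_{ix}$ are diagonal, and let $\cd$ be the resulting canonical masa of $\cb$. Put
\[
\ct = \cd + \sum g_{ix}\cb g_{jy},
\]
where the sum is over distinct pairs $(i,x)$, $(j,y)$ with $i \le j$ and $x \le y$. Then $\ct$ is the closed union of the digraph subalgebras $\ct \cap B_k$, and $\ct \cap \ct^* = \cd$. By Lemma 4.3 (i) it contains $\phi(A(G))$.

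Let $\ca = c(\ct;\phi(A(G)))$. As before, $\ca$ is locally approximated by digraph subalgebras. Its diagonal is $\ca \cap \ca^* = c(\cd;\phi(\IC^V))$, which is a masa in $c(\cb;\phi(M_V))$. So $\ca$ is triangular.

Suppose that $\ca$ is the closed union of increasing digraph subalgebras $A_k$. The proof of Theorem 5.2 gives homomorphisms $\psi_m : A(G) \to \ct$ which converge to $\phi$ and have range in $\bigcup_k \pi_m(A_k)$. Fix $m$ and write $T_k = \pi_m(A_k)$.

We claim that $P_1 \in T_k$ for large $k$. The map $\Lambda(a) = \sum g_{ix}ag_{ix}$ is a contractive homomorphism of $\ct$ onto $\cd$. It fixes the projections of $\ct$, which all lie in $\cd$, and it annihilates elements of square zero, since $\cd$ is a commutative $C^*$-algebra. The algebra $T_k$ is spanned by elements of these two kinds, so $\Lambda(T_k) \subseteq T_k$. Hence some $T_k \cap \cd$ contains an element $a$ with $\|a - P_1\| < \frac12$. This element has finite spectrum, and $P_1$ is its spectral projection for the half-plane $\mathrm{Re}\, z > \frac12$. So $P_1$ is a polynomial in $a$ without constant term, and the claim follows.

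Consequently $R = \bigcup_k P_1C^*(T_k)P_1$ is a locally finite algebra, and it is dense in $P_1C^*(\ct)P_1$. Under the identification $P_1\cb P_1 = M_V \ot Q$ the algebra $\ct$ contains $e_{xy} \ot Q$ for every $x < y$. As $G$ is connected these spaces generate $M_V \ot Q$, and so $R$ is dense in $M_V \ot Q$.

Compression by $P_1$ is multiplicative on $\ct$. The maps $a \mapsto P_1\psi_m(a)P_1$ are therefore homomorphisms which converge to $\rho_{w^\circ}$, and each has its range in a dense locally finite subalgebra. This contradicts Lemma 4.2.
\end{proof}

\begin{remark}
The complex of a finite-dimensional nest algebra is a simplex, and so curvature gives no obstruction for these algebras. Haworth's theorem covers nest algebras with a fixed number of atoms. We have not decided whether local approximation by nest algebras with arbitrarily many atoms implies a star-extendible limit decomposition.
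\end{remark}

\end{document}
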